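# A SHORT PROOF OF THE BLOCH–KATO CONJECTURE FOR HECKE CHARACTERS OF A CM ELLIPTIC CURVE

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

Let $K$ be an imaginary quadratic field of class number one. Let $E/\mathbf Q$ be an elliptic curve with complex multiplication by the integers of $K$, and let $\psi$ be its Hecke character. The character $\psi^k\bar\psi^{-j}$ defines a motive $\mathcal M_{k,j}$ over $\mathbf Q$ with $L(\mathcal M_{k,j},0)=L(\bar\psi^{k+j},k)$.

**Main Theorem.** *If $j\ge0$ and $k-j>1$, then $\mathcal M_{k,j}$ satisfies the $p$-part of the Tamagawa number conjecture for every prime $p$.*

This contains the main theorem of B. Han's thesis. We compute the dual exponential of twisted elliptic units directly, as a residue, on the universal vector extension of $E$. One calculation covers all $j$ and all $p$, whether split, inert or ramified, and of good or bad reduction. It uses no earlier explicit reciprocity law. The theorem then follows from the main conjecture for $K$.

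# CHAPTER 1. INTRODUCTION

The class number formula and the conjecture of Birch and Swinnerton-Dyer both express an $L$-value through volumes and the order of an arithmetic group. Bloch and Kato [BK] proposed a formula of this kind for general motives. For Hecke characters of $K$ there are two things to prove. The main conjecture of Iwasawa theory relates elliptic units to Galois cohomology. An explicit reciprocity law must then relate the same units to the $L$-value.

Harrison [Har] treated split primes for $K=\mathbf Q(i)$ and $j=0$, and Guo [G] treated large ordinary primes. Han's theorem [Han] concerns split $p\ne2,3$, and nonsplit $p$ for which the character is nontrivial on $\mathrm{Gal}(K(E[\mathfrak p])/K)$. His argument leaves a power of the discriminant unresolved at ramified primes.

The main difficulty is the reciprocity law for $j>0$. Han starts from Kato's law for Lubin–Tate groups [K1], which gives $j=0$ and has recently been reproved in [SV]. He passes to $j>0$ by congruences in a tower of fields, separating cases by the splitting of $p$ and the reduction of $E$. Tsuji [Ts] generalizes Kato's law by means of formal moduli. Another route compares elliptic units with Beilinson elements and uses the reciprocity law for modular curves [K2, §15].

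Our aim is to replace all of this by a short calculation. With coefficients in a quotient of $B_{\rm dR}^+$, the twisted elliptic unit is a limit of Riemann sums for $y^{-k}\bar y^{\,j}\,d\log\theta$. On the universal vector extension, the binomial theorem approximates this form by a Laurent polynomial in $y$ times $dy$. Every term except $dy/y$ has a Galois equivariant primitive and so gives a coboundary. The coefficient of $dy/y$ is an Eisenstein–Kronecker number.

As in Han's proof, the main conjecture is an input. It is due to Rubin [R], and we quote it in the form of Johnson-Leung and Kings [JK], who removed the restrictions on $p$. The other inputs are standard: Kronecker's theta expansion, the $p$-adic periods of an elliptic curve, Tate's theorem on $\mathbf C_p$, and duality.

Several ideas are borrowed. Lifting torsion points to period rings in order to trivialize Kummer classes comes from Fontaine [F] and Kato [K1]. Expanding the resulting cocycles is in the spirit of Colmez's treatment of Kato's Euler system [C2]. Katz [Kz] relates Eisenstein series to the universal extension. The descent by determinants follows Kato and Burungale–Flach [BF], who treat $(k,j)=(1,0)$. The passage from $K$ to $\mathbf Q$ by a square root is Milne's [M]. The step we believe to be new is the residue calculation of §4.2.

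The paper is arranged as follows.

- Chapter 2 reduces the conjecture to a formula over $K$ and recalls the periods of $E$.
- Chapter 3 defines the special element, states the reciprocity law and deduces the local index formula.
- Chapter 4 proves the reciprocity law.
- Chapter 5 computes the Shafarevich–Tate group.

# CHAPTER 2. THE MOTIVE; PRELIMINARY RESULTS

## 2.1 The Tamagawa number conjecture

Let $V,D$ be the Betti and de Rham realizations of a motive over $\mathbf Q$ of weight $\le-2$. Let $M\subset V$ be a lattice with $M\otimes\hat{\mathbf Z}$ Galois stable. Following [BK, §5], put
$$A(\mathbf Q_\ell)=H^1_f(\mathbf Q_\ell,M\otimes\hat{\mathbf Z}),\qquad A(\mathbf R)=\big((D/D^0)_{\mathbf C}/M\big)^+ .$$
A basis of $\det D/D^0$ gives Haar measures $\mu_\ell,\mu_\infty$ on these groups through the exponential maps.

For our motives $A(\mathbf R)$ is compact, and we shall prove that $H^1_f(\mathbf Q,V\otimes\mathbf Q_p)=0$ for all $p$. The group of global points is then $H^0(\mathbf Q,M\otimes\mathbf Q/\mathbf Z)$. The group $\text{Ш}(M)$ consists of the classes in $H^1(\mathbf Q,M\otimes\mathbf Q/\mathbf Z)$ which lie in $A(\mathbf Q_\ell)\otimes\mathbf Q/\mathbf Z$ for every $\ell\le\infty$. The conjecture [BK, 5.15] says that $\text{Ш}(M)$ is finite and that
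$$\beta(M)=\frac{\#\text{Ш}(M)\ \mu_\infty(A(\mathbf R))\prod_{\ell\in S}\mu_\ell(A(\mathbf Q_\ell))}{L_S(V,0)\ \#H^0(\mathbf Q,M\otimes\mathbf Q/\mathbf Z)\ \#H^0(\mathbf Q,M^*\otimes\mathbf Q/\mathbf Z(1))}$$
equals $1$. Its $p$-part says that $\beta(M)$ is a $p$-adic unit.

Here $S$ is any sufficiently large finite set of primes, and the expression does not depend on $S$ or on the basis. Neither the finiteness of $\text{Ш}(M)$ nor the value $\beta(M)$ depends on the lattice [BK, Prop. 5.14].

## 2.2 The motive of a Hecke character

Let $\mathcal O$ be the ring of integers of $K\subset\mathbf C$, and let $-d$ be its discriminant. Write $E$ as $y^2=4x^3-g_2x-g_3$ with $\omega=dx/y$. Choose an $\mathcal O$-basis $\gamma$ of $H_1(E(\mathbf C),\mathbf Z)$ and put $\Omega=\int_\gamma\omega$. Put also
$$\nu=\frac{\pi}{\mathrm{area}(\mathbf C/\mathcal O\Omega)}=\frac{2\pi}{\sqrt d\,|\Omega|^2}.$$
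The class $\eta$ of $\nu\,d\bar z$ equals $-(x+s_2)\omega$ for a constant $s_2\in K$. An element $a\in\mathcal O$ multiplies $\omega$ by $a$ and $\eta$ by $\bar a$. Let $\hat\omega,\hat\eta$ be the dual basis.

Fix $j\ge 0$ and $k>j+1$. Put $m=k+j$ and $\varphi=\psi^k\bar\psi^{-j}$. The motive $\mathcal M_{k,j}$ is the rank two factor of $h_1(E)^{\otimes m}(-j)$ obtained by taking the tensor power over $K$. It is defined over $\mathbf Q$ and has weight $j-k$. We use the lattice
$$M=\mathcal Oe,\qquad e=\gamma^{\otimes m}\otimes(2\pi i)^{\otimes-j}.$$
The line $D/D^0$ is spanned by $\delta=\hat\omega^{\otimes m}(-j)$. The image of $e$ in $(D/D^0)_{\mathbf C}$ is $\Pi\delta$, where
$$\Pi=\Omega^m(2\pi i)^{-j}.$$

**Main Theorem.** *For $\mathcal M_{k,j}$, the group $\text{Ш}(M)$ is finite and $\beta(M)=1$.*

*Notation.* Fix a prime $p$. Let $N$ be a positive integer divisible by $6pd$, by the conductor of $\psi$ and by the primes in $S$. Enlarge $S$ to the set of primes dividing $N$. Put
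$$L_N=\sum_{(\mathfrak b,N)=1}\varphi(\mathfrak b)^{-1}\mathbf N\mathfrak b^{-s}\Big|_{s=0}=L_S(V,0),\qquad \mathcal L=L_N/\Pi .$$
The Euler product shows that $L_N>0$; when $k-j=2$ one also uses Hecke's nonvanishing theorem on the edge of the critical strip. Lemma 3 will show that $\mathcal L\in K$.

Write $\mathcal O_p=\mathcal O\otimes\mathbf Z_p$ and $K_p=K\otimes\mathbf Q_p$. For $a\in K^\times$ put $\|a\|=|a\bar a|_p^{-1}$. Let
$$T=\mathcal O_pe,\qquad T'=\mathrm{Hom}(T,\mathbf Z_p(1))=\mathcal O_pe',\qquad \langle ae,be'\rangle=\mathrm{Tr}(ab/\sqrt{-d})\,\epsilon,$$
where $\epsilon=(\exp(2\pi i/p^r))_r$. We also write $\psi:G_K\to\mathcal O_p^\times$ for the action on $T_pE$, so that $\chi=\psi\bar\psi$ is the cyclotomic character. Then $G_K$ acts on $e$ by $\varphi$ and on $e'$ by $\varphi^{-1}\chi$.

Put $W=T\otimes\mathbf Q_p/\mathbf Z_p$ and $W'=T'\otimes\mathbf Q_p/\mathbf Z_p$. Let $\mathrm{Sel}\subset H^1(K,W)$ be defined by the local conditions $H^1_f(K_v,T)\otimes\mathbf Q_p/\mathbf Z_p$. For $v\mid p$, let $\mu_v$ be the measure on $H^1_f(K_v,T)$ obtained through $\exp$ by giving $\mathcal O_v\delta$ volume one. For $v\nmid p$, let $\mu_v$ be counting measure.

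**Proposition 1.** *The Main Theorem holds if, for every $p$, the group $\mathrm{Sel}$ is finite and*
$$\|\mathcal L\|=\frac{\#\mathrm{Sel}\ \prod_{v\mid N}\mu_v(H^1_f(K_v,T))}{\#H^0(K,W)\ \#H^0(K,W')}.\tag{2.1}$$

*Proof.* Consider the lattice $\tilde M=M\otimes\mathbf Z[\mathrm{Gal}(K/\mathbf Q)]$ in $\mathcal M_{k,j}\otimes h^0(\mathrm{Spec}\,K)$. Normalize the measures by the lattice $\mathcal O\delta$ in its tangent space $K\delta$. The group of real points is $\mathbf C/\mathcal O\Pi$, of volume $|\Pi|^2$, and the $L$-value is $L_N^2$. Their ratio is $\mathcal L\bar{\mathcal L}$.

By Shapiro's lemma, the Galois cohomology of $\tilde M$ over $\mathbf Q$ is that of $M$ over $K$. Finiteness of $\mathrm{Sel}$ therefore gives the vanishing of $H^1_f$ announced in §2.1, and $\text{Ш}(\tilde M)[p^\infty]=\mathrm{Sel}$. The factors of $\beta(\tilde M)$ other than $\#\text{Ш}$ form a positive rational number independent of $S$. By (2.1), its $p$-part is $1/\#\mathrm{Sel}$ for every $p$. Hence $\text{Ш}(\tilde M)$ is finite and $\beta(\tilde M)=1$.

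The endomorphism $\sqrt{-d}$ is defined over $K$ and changes sign under conjugation. It thus identifies $\mathcal M_{k,j}$ with its twist by the quadratic character of $K$. So $\tilde M$ and $M\oplus M$ are lattices in isomorphic motives. It follows that $\text{Ш}(M)$ is finite and $\beta(M)^2=1$. Since $\beta(M)>0$, we are done. ∎

## 2.3 The universal extension and its periods

Let $E^\natural$ be the universal extension of $E$ by $\mathbf G_a$. Its invariant differentials are identified with $H^1_{\rm dR}(E)$. In coordinates with $dz=\omega$ and $dz^*=\eta$,
$$E^\natural(\mathbf C)=\mathbf C^2/\{(\lambda,\nu\bar\lambda):\lambda\in\mathcal O\Omega\}.$$
An element $a\in\mathcal O$ acts by $(az,\bar az^*)$. Above $E\setminus\{0\}$ the coordinate ring is $K[\wp,\wp',Z]$, where $Z=\zeta(z)-s_2z-z^*$ (see [Kz, Appendix C]). A torsion point $z_0$ of $E$ has a unique torsion lift $(z_0,\nu\bar z_0)$. We always identify the point with this lift.

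Fix $v\mid p$ and an embedding $\iota:\bar{\mathbf Q}\to\bar{\mathbf Q}_p\subset B_{\rm dR}^+$ inducing it. Let $F/K_v$ be a finite extension over which $E$ has good reduction. Let $\mathcal E,\mathcal E^\natural$ be the smooth models over $\mathcal O_F$, and put
$$G=G_F,\qquad B=B^+_{\rm dR}/\mathrm{Fil}^{k+1},\qquad t=\log[\epsilon].$$
The ring $B$ is a $p$-adic Banach algebra. The subring $R$ generated by $\mathcal O_F$ and the image of $A_{\inf}$ is open, bounded and $G$-stable. It surjects onto $\mathcal O_{\mathbf C_p}$ with nilpotent kernel. In particular $R$ is local and, by smoothness, $\mathcal E^\natural(R)\to E(\mathbf C_p)$ is onto.

Let $J$ be the kernel of $E^\natural(B)\to E(\mathbf C_p)$. The logarithm in the coordinates $(z,z^*)$ identifies $J$ with $\mathrm{Fil}^1B\oplus B$, and we write its elements as pairs. The subgroup $J_R=J\cap\mathcal E^\natural(R)$ is generated by $\mathbf G_a(R)$ and the points of the formal group with coordinates in $R\cap\mathrm{Fil}^1B$. On these nilpotent coordinates the logarithm and exponential are fixed polynomials. So $J_R$ is a bounded open subgroup of $J$, and hence a closed $\mathbf Z_p$-submodule.

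We use the following description of the de Rham comparison isomorphism of $E$ ([W]; see also [C1]). If $x=(x_r)\in T_pE$ and $\hat x_r\in\mathcal E^\natural(R)$ lifts $x_r\in E(\mathbf C_p)$, then
$$\lim_r p^r\hat x_r=\Big(\int_x\omega,\int_x\eta\Big)\quad\text{in }J.\tag{2.2}$$
Other conventions change only signs, which will not matter.

Let $t_1,t_2\in B_{\rm dR}^+$ be the $p$-adic periods of $\omega,\eta$ along $\gamma$. For $\sigma\in G$ we have
$$\sigma t_1=\psi(\sigma)t_1,\qquad\sigma t_2=\bar\psi(\sigma)t_2 .$$
Here and below, elements of $\mathcal O_p$ are mapped to $B_{\rm dR}^+$ by $\iota$. Since the comparison respects filtrations, $t_1$ generates $\mathrm{Fil}^1$ and $t_2$ is a unit. Since it respects cup products,
$$t_1t_2/t=\pm\,\Omega\cdot\nu\bar\Omega/2\pi i=\pm1/\sqrt{-d}.$$
The $p$-adic $\delta$-coordinate of $e$ is therefore
$$\Pi_p=t_1^mt^{-j}=\pm(\sqrt{-d})^{-j}\,t_1^kt_2^{-j}.\tag{2.3}$$
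It generates $\mathrm{Fil}^k$, and $\sigma\Pi_p=\varphi(\sigma)\Pi_p$.

# CHAPTER 3. LOCAL TAMAGAWA NUMBERS; THE DUAL EXPONENTIAL MAP

## 3.1 Local Tamagawa numbers

The curve $E$ has potentially good reduction everywhere, and the weight $j-k$ is nonzero. So no Euler factor of the motive over $K$ vanishes at $s=0$. By [BK, Thm. 4.1], $H^1_f(K_v,T)$ is finite for $v\nmid p$, and
$$\exp:K_p\delta\longrightarrow\bigoplus_{v\mid p}H^1_f(K_v,T)\otimes\mathbf Q_p$$
is bijective. It is $K_p$-linear, because $K$ acts on $\delta$ by scalars. For every finite $v$, the torsion subgroup of $H^1_f(K_v,T)$ is $H^0(K_v,W)$.

Let $X\subset K_p$ be the lattice for which $\exp(X\delta)$ is the image of $\bigoplus_{v\mid p}H^1_f(K_v,T)$. Giving $\mathcal O_p$ volume one, we get
$$\prod_{v\mid N}\mu_v(H^1_f(K_v,T))=\mathrm{vol}(X)\prod_{v\mid N}\#H^0(K_v,W).\tag{3.1}$$
Local duality [BK, Prop. 3.8] gives
$$\mathcal H:=\bigoplus_{v\mid N}H^1(K_v,T')/H^1_f(K_v,T')=\mathrm{Hom}(X,\mathbf Z_p).\tag{3.2}$$
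We shall not need the value of $\mathrm{vol}(X)$.

## 3.2 The special element and the dual exponential map

For $n\ge0$ put $q=Np^n$. By complex multiplication, $K_n=K(E[q])$ is the ray class field modulo $q$, and the Artin symbol of $\mathfrak b$ acts on $E[q]$ as $\psi(\mathfrak b)$. Thus $Y_n=\mathrm{Gal}(K_n/K)$ is a subgroup of $(\mathcal O/q)^\times$. The map $\mathfrak b\mapsto\psi(\mathfrak b)$ is a bijection from the integral ideals prime to $N$ onto the elements of $\mathcal O$ whose class lies in $Y_n$.

Put $Y=\varprojlim Y_n$. For $y$ in $Y$ or $Y_n$, let
$$P_n(y)=y\Omega/q\in E[q].$$
In $p$-adic formulas, $y$ and $\bar y$ denote the component of $y\in Y$ in $\mathcal O_p^\times$ and its conjugate. Thus $\varphi(y)=y^k\bar y^{-j}$.

Take $\alpha=1+N\sqrt{-d}$. It lies in $Y$, because $\psi((\alpha))=\alpha$. Since $|\alpha|>1$ and $\alpha/\bar\alpha$ is not a root of unity,
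$$\rho:=\alpha\bar\alpha-\alpha^k\bar\alpha^{-j}\ne0 .$$
Let $\theta\in K(E)^\times$ be the function with divisor $\alpha\bar\alpha\,(0)-E[\alpha]$ which is invariant under the norm maps $[b]_*$ for integers $b$ prime to $\alpha$. The elliptic units $u_n=\theta(P_n(1))\in\mathcal O_{K_n}^\times$ are norm compatible ([K2, 15.4–15.5], [JK, §3.2]). The special element is their twist
$$c=\varprojlim_n\ \mathrm{cores}_{K_n/K}\big(u_n\otimes e'\epsilon^{-1}\bmod p^n\big)\in H^1(\mathcal O[1/N],T').$$

Return to the place $v$. Let $B'$ be $B$ with the twisted action $\sigma*b=\varphi(\sigma)^{-1}\sigma b$ of $G$. The map
$$T'\to B',\qquad be'\mapsto\iota(b)\,t$$
is equivariant. Let $c_B\in H^1(G,B')$ be the image of $c$.

**Lemma 1.** *(1) The space $H^1(G,B')$ has dimension one over $F$, with basis $\Pi_p\log\chi$.*

*(2) A uniform limit of coboundaries $G\to B'$ is a coboundary.*

*(3) We have $c_B=\pm\sqrt{-d}\,\langle\delta,\exp_v^*c\rangle\,\Pi_p\log\chi$.*

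*Proof.* Division by $\Pi_p$ identifies the graded pieces of $B'$ with $\mathbf C_p(i-k)$ for $0\le i\le k$. By Tate [Ta], $H^0$ and $H^1$ vanish on those with $i<k$, and $H^1(G,\mathbf C_p)=F\log\chi$. This proves (1).

The coboundary map from $B'$ to the Banach space of continuous cocycles therefore has finite-dimensional cokernel. By the open mapping theorem its image is closed, which is (2).

By the general description of $\exp^*$ [K1, II, Thm. 1.4.1], the image of $c$ in $H^1(G,B^+_{\rm dR}\otimes T')$ is $\pm\log\chi\cup\exp^*_vc$. Our map $T'\to B'$ is $\sqrt{-d}\,\Pi_p\langle\delta,\cdot\rangle$, by the definitions of $e'$ and $\Pi_p$. This gives (3). ∎

## 3.3 The explicit reciprocity law

**Theorem 1.** *For every $v\mid p$ we have $c_B=\pm\rho\mathcal L\,\Pi_p\log\chi$. Equivalently,*
$$\langle\delta,\exp^*_vc\rangle=\pm\rho\mathcal L/\sqrt{-d}.$$

The proof occupies Chapter 4.

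**Corollary.** *The map $\mathcal O_p\to\mathcal H$, $a\mapsto ac$, is injective, and $[\mathcal H:\mathcal O_pc]=\|\rho\mathcal L\|/\mathrm{vol}(X)$.*

*Proof.* The lattice $\mathcal O_p$ is self-dual for $\mathrm{Tr}(ab/\sqrt{-d})$. So (3.2) identifies $\mathcal H$ with a lattice in $K_p$ of volume $\mathrm{vol}(X)^{-1}$. Since $\exp^*$ is the transpose of $\exp$, Theorem 1 says that $c$ corresponds to $(\pm\rho\mathcal L)_{v\mid p}$. This element generates a lattice of volume $\|\rho\mathcal L\|^{-1}$. ∎

# CHAPTER 4. COMPUTATION OF THE DUAL EXPONENTIAL MAP

## 4.1 Eisenstein series on the universal extension

Let $\vartheta$ be the Weierstrass sigma function multiplied by $\exp(-s_2z^2/2)$, and put
$$\Theta(z,w)=\frac{\vartheta(z+w)}{\vartheta(z)\vartheta(w)}.$$
For $z_0\notin\mathcal O\Omega$, let $e_{a,b}(z_0)$ be the value at $s=0$ of the analytic continuation of $\sum_{x\in z_0+\mathcal O\Omega}\bar x^ax^{-b}|x|^{-2s}$. Kronecker's formula, in the form of [BKo, Introduction, Thm. 1], is
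$$\exp(-w\nu\bar z_0)\,\Theta(z_0+z,w)=\frac1w+\sum_{a\ge0,\ b\ge1}\nu^ae_{a,b}(z_0)\,(-z)^{b-1}\frac{(-w)^a}{a!}.\tag{4.1}$$

Define functions $f_a$ by
$$\exp(-wz^*)\big(\alpha\bar\alpha\,\Theta(z,w)-\alpha\,\Theta(\alpha z,w/\bar\alpha)\big)=\sum_{a\ge0}f_a(z,z^*)\frac{(-w)^a}{a!}.\tag{4.2}$$
The two poles at $w=0$ cancel. Let $U\subset E^\natural$ be the inverse image of $E\setminus E[\alpha]$.

**Lemma 2.** *The $f_a$ are regular functions on $U$, defined over $K$. Moreover $f_0=\partial_z\log\theta$, and*
$$f_j(z,z^*+h)=\sum_{a=0}^j\binom ja h^{j-a}f_a(z,z^*).\tag{4.3}$$

*Proof.* Taylor's formula for $\log\vartheta$ gives
$$\exp(-wz^*)\,\Theta(z,w)=\vartheta(w)^{-1}\exp\Big(wZ-\frac{s_2w^2}2-\sum_{r\ge2}\wp^{(r-2)}(z)\frac{w^r}{r!}\Big).$$
The coefficients of this series in $w$ lie in $K[\wp,\wp',Z]$. The second term of (4.2) is obtained from it by pulling back along $\alpha$ and rescaling $w$. This proves the first claim.

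The function $\vartheta(z)^{\alpha\bar\alpha}/\vartheta(\alpha z)$ is periodic up to sign and has the divisor of $\theta$. It is therefore a constant multiple of $\theta$, and its logarithmic derivative is $f_0$. Finally, (4.3) follows on multiplying (4.2) by $\exp(-wh)$. ∎

Put $f_{j,b}=\partial_z^{\,b-1}f_j/(b-1)!$. These functions are also regular on $U$ and defined over $K$.

**Lemma 3.** *For every $n$,*
$$\sum_{y\in Y_n}f_{j,k}(P_n(y))=(-1)^{k-1}q^{k-j}(\sqrt{-d})^{-j}\rho\mathcal L .$$
*In particular $\mathcal L\in K$.*

*Proof.* At a torsion point $z_0$ of $U$, comparison of (4.1) and (4.2) gives
$$f_{j,k}=(-1)^{k-1}\nu^j\big(\alpha\bar\alpha\,e_{j,k}(z_0)-\alpha^k\bar\alpha^{-j}e_{j,k}(\alpha z_0)\big).$$
The bijection $\mathfrak b\mapsto\psi(\mathfrak b)$ of §3.2 gives
$$\sum_{y\in Y_n}e_{j,k}(y\Omega/q)=q^{k-j}\bar\Omega^j\Omega^{-k}L_N .$$
Multiplication by $\alpha$ permutes $Y_n$, and $(\nu\bar\Omega)^j\Omega^{-k}=(\sqrt{-d})^{-j}/\Pi$. The formula follows. Its left side is a trace from $K_n$ to $K$. ∎

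## 4.2 The calculation

We write $O(1)$ for an element of $p^{-C}R$ and $O(q)$ for an element of $qp^{-C}R$. The constant $C$ must be independent of $n$, of the points of $Y$ involved, and of $\sigma\in G$.

For $y\in Y$ put
$$Q_n(y)=P_n(y)+\Big(\frac{yt_1}q,\ \frac{\bar yt_2}q\Big)\in E^\natural(B).$$
Then $\sigma Q_n(y)=Q_n(\sigma y)$. The two summands need not be integral, but their sum is.

**Lemma 4.** *The point $Q_n(y)$ lies in $\mathcal E^\natural(R)$. For each regular function $f$ on $U$, we have $f(Q_n(y))=O(1)$.*

*Proof.* Let $x\in T_pE$, and write the lifts in (2.2) as $\hat x_r=x_r+h_r$ with $h_r\in J$. Then $ph_{r+1}-h_r\in J_R$, so the limit in (2.2) is congruent to $p^rh_r$ modulo $p^rJ_R$. Hence
$$x_r+p^{-r}\Big(\int_x\omega,\int_x\eta\Big)\in\mathcal E^\natural(R).$$
A torsion point $P$ of order $l$ prime to $p$ is itself integral. Indeed, if $P+h$ is an integral lift, then $lh\in J_R$, and so $h\in J_R$.

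Now write $q=p^rN'$ with $p\nmid N'$, and take $x=y\gamma/N'$. Then $x_r$ is the $p$-primary part of $P_n(y)$, and the first claim follows.

Let $\mathcal U\subset\mathcal E^\natural$ be the inverse image of $\mathcal E\setminus\mathcal E[\alpha]$. The prime-to-$p$ part of $\alpha P_n(y)$ has order $N'>1$, so this point has nonzero reduction. As $R$ is local, $Q_n(y)\in\mathcal U(R)$. Some multiple $p^Cf$ is regular on $\mathcal U$, which proves the second claim. ∎

We now define the primitive described in the introduction:
$$H_n(y)=\Big(\frac{-q}{t_2}\Big)^j\left[\ \sum_{b=1}^{k-1}f_{j,b}(P_n(y))\Big(\frac{t_1}q\Big)^b\frac{y^{b-k}}{b-k}\ +\ f_{j,k}(P_n(y))\Big(\frac{t_1}q\Big)^k\log y\right].$$

**Lemma 5.** *If $y_0,y_1\in Y$ have the same image in $Y_n$, then*
$$H_n(y_1)-H_n(y_0)=\varphi(y_0)^{-1}\log\frac{\theta(Q_n(y_1))}{\theta(Q_n(y_0))}+O(q).$$

*Proof.* Write $P=P_n(y_0)=P_n(y_1)$, and $y_1=y_0+qs_1$ in $\mathcal O_v$. For a variable $s$, put $Q(s)=Q_n(y_0)+(st_1,0)$. Since $t_1^{k+1}=0$ in $B$, Taylor's formula shows that $f_a(Q(s))$ is a polynomial in $s$ of degree at most $k$. Its coefficients are $O(1)$, by Lemma 4 applied to the derivatives of $f_a$.

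The points $Q(s_1)$ and $Q_n(y_1)$ have the same image in $E(B)$. Hence, integrating term by term,
$$\log\frac{\theta(Q_n(y_1))}{\theta(Q_n(y_0))}=\int_0^{s_1}t_1f_0(Q(s))\,ds.\tag{4.4}$$

On the other hand,
$$P+\Big(\frac{(y_0+qs)t_1}q,\,0\Big)=Q(s)+\Big(0,\,-\frac{\bar y_0t_2}q\Big).$$
Evaluate $t_1(-q/t_2)^jf_j$ at this point, using Taylor's formula on the left and (4.3) on the right. We obtain
$$\begin{aligned}q\Big(\frac{-q}{t_2}\Big)^j\sum_{b=1}^kf_{j,b}(P)\Big(\frac{t_1}q\Big)^b(y_0+qs)^{b-1}&=t_1\sum_{a=0}^j\binom ja\bar y_0^{\,j-a}\Big(\frac{-q}{t_2}\Big)^af_a(Q(s))\\&=\bar y_0^{\,j}\,t_1f_0(Q(s))+O(q),\end{aligned}\tag{4.5}$$
where the estimate holds coefficient by coefficient.

Multiply (4.5) by $(y_0+qs)^{-k}$ and integrate from $0$ to $s_1$. The left side becomes exactly $H_n(y_1)-H_n(y_0)$. For the right side, the binomial series gives
$$\int_0^{s_1}s^r(y_0+qs)^{-k}ds=y_0^{-k}\int_0^{s_1}s^rds+O(q)\qquad(0\le r\le k),$$
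because the numbers $q^{i-1}/(r+i+1)$ with $i\ge1$ are uniformly bounded $p$-adically. So the right side becomes $y_0^{-k}\bar y_0^{\,j}$ times (4.4), up to $O(q)$. ∎

*Proof of Theorem 1.* Fix a continuous cocycle representing $c$, and write $c_B(\sigma)$ for its image in $B'$. For functions $G\to B'$, let $\approx$ denote equality up to a coboundary, which may depend on $n$, and a term $O(q)$. Choose representatives $\Sigma\subset Y$ for $Y_n$. Given $\sigma\in G$ and $y\in\Sigma$, let $y'\in\Sigma$ represent $\sigma y$. The map $y\mapsto y'$ permutes $\Sigma$.

*Step 1: the Kummer cocycle.* For $y\in\Sigma$, choose a compatible system $u_y^\flat$ of $p$-power roots of $\theta(P_n(y))$. Define $\kappa(\sigma,y)\in\mathbf Z_p$ by $\sigma u^\flat_y=\epsilon^{\kappa(\sigma,y)}u^\flat_{y'}$.

Under Shapiro's lemma, $u_n$ corresponds to the cocycle $\sum_y\kappa(\sigma,y)[y']\otimes\epsilon$ with values in $\mathbf Z_p[Y_n](1)$. The twisted corestriction defining $c$ is induced by $[y]\otimes\epsilon\mapsto\varphi(y)^{-1}e'\bmod p^n$. Therefore
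$$c_B(\sigma)\approx\sum_{y\in\Sigma}\varphi(y')^{-1}\kappa(\sigma,y)\,t .$$

Put $\lambda_y=\log\big([u_y^\flat]/\theta(Q_n(y))\big)$, where the brackets denote the Teichmüller lift. The argument of this logarithm lies in $1+\mathrm{Fil}^1B$, and it is $O(1)$ by Lemma 4 applied to $1/\theta$. The logarithm is a fixed polynomial there, so $\lambda_y=O(1)$. Applying $\sigma$ to $\lambda_y$ gives
$$\kappa(\sigma,y)\,t=\sigma\lambda_y-\lambda_{y'}+\log\frac{\theta(Q_n(\sigma y))}{\theta(Q_n(y'))}.$$
We have $\varphi(y')^{-1}=\varphi(\sigma y)^{-1}+O(q)$. So, up to $O(q)$, the first two terms contribute the coboundary of $\sum_y\varphi(y)^{-1}\lambda_y$. Lemma 5 applies to the third term, and yields
$$c_B(\sigma)\approx\sum_{y\in\Sigma}\big(H_n(\sigma y)-H_n(y')\big)=\sum_{y\in\Sigma}\big(H_n(\sigma y)-H_n(y)\big).\tag{4.6}$$

*Step 2: the residue.* The twisted action of $\sigma$ multiplies $t_1^bt_2^{-j}$ by $\psi(\sigma)^{b-k}$. This is also the factor by which $y^{b-k}$ changes when $y$ is replaced by $\sigma y$. Moreover $\sigma f_{j,b}(P_n(y))=f_{j,b}(P_n(\sigma y))$. Thus every term of $H_n$ is equivariant except the logarithmic one, and
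$$H_n(\sigma y)=\sigma*H_n(y)+(-1)^jq^{j-k}\,t_1^kt_2^{-j}\,f_{j,k}(P_n(\sigma y))\,\log\psi(\sigma).$$
Substitute this in (4.6) and discard the coboundary of $\sum_yH_n(y)$. By Lemma 3 and (2.3), the powers of $q$ and of $\sqrt{-d}$ cancel. What remains is
$$c_B(\sigma)\approx\pm\rho\mathcal L\,\Pi_p\log\psi(\sigma).$$
Neither side depends on $n$. Letting $n\to\infty$, Lemma 1(2) shows that the two sides are cohomologous.

Finally, let $\tau\in\mathbf C_p^\times$ be the image of $t_2$. For the Iwasawa logarithm,
$$\log\chi(\sigma)-\log\psi(\sigma)=\log\bar\psi(\sigma)=(\sigma-1)\log\tau .$$
So $\Pi_p\log\psi$ and $\Pi_p\log\chi$ are cohomologous in $\mathbf C_p\Pi_p=\mathrm{Fil}^kB'$. ∎

# CHAPTER 5. THE SHAFAREVICH–TATE GROUP

In this chapter $H^i(\,\cdot\,)$ means $H^i(\mathcal O[1/N],\,\cdot\,)$.

## 5.1 Descent from the main conjecture

Fix $v\mid p$, and let $\varphi_v,T'_v,c_v$ be the components of $\varphi,T',c$ for the factor $\mathcal O_v$ of $\mathcal O_p$. Write $Y=\Delta\times\Gamma$, with $\Delta$ finite and $\Gamma\cong\mathbf Z_p^2$, and put $\Lambda=\mathcal O_v[[\Gamma]]$. Let $\Psi:Y\to\Lambda^\times$ be the character equal to $\varphi_v^{-1}$ on $\Delta$ and tautological on $\Gamma$. Put $\mathbf T=\Lambda(\Psi)(1)$.

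By Shapiro's lemma, the units $u_n$ define a class $\mathbf c\in H^1(\mathbf T)$. The action of the Artin symbol of $(\alpha)$ on the units becomes multiplication by $\Psi(\alpha)^{-1}$.

**Theorem 2** (the main conjecture; [R], [JK, Thm. 5.2 and Cor. 5.3]). *The $\Lambda$-module $H^1(\mathbf T)$ has rank one. The modules $H^1(\mathbf T)/\Lambda\mathbf c$ and $H^2(\mathbf T)$ are torsion, and*
$$\mathrm{char}\big(H^1(\mathbf T)/\Lambda\mathbf c\big)=\big(\alpha\bar\alpha-\Psi(\alpha)^{-1}\big)\,\mathrm{char}\,H^2(\mathbf T).$$

In the language of determinants used in [JK] and [BF, §§4.1–4.2], this says that $(\alpha\bar\alpha-\Psi(\alpha)^{-1})^{-1}\mathbf c$ is a basis of $\det_\Lambda^{-1}R\Gamma(\mathcal O[1/N],\mathbf T)$. There is no condition on $p$ or on the character of $\Delta$.

**Lemma 6.** *The groups $H^1(T')/\mathcal O_pc$ and $H^2(T')$ are finite, and*
$$\#\big(H^1(T')/\mathcal O_pc\big)=\|\rho\|\cdot\#H^2(T').$$

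*Proof.* Let $\Lambda\to\mathcal O_v$ be the map given by $\varphi_v^{-1}$ on $\Gamma$, and let $\mathfrak q$ be its kernel. It sends $\mathbf T$ to $T'_v$, the class $\mathbf c$ to $c_v$, and $\alpha\bar\alpha-\Psi(\alpha)^{-1}$ to $\rho\ne0$.

Let $\mathcal C$ be the cone of $\mathbf c:\Lambda[-1]\to R\Gamma(\mathcal O[1/N],\mathbf T)$. As $K$ has no real place, $\mathcal C$ is perfect and its formation commutes with derived base change. We have $H^0(T'_v)=0$, and $c_v$ is not torsion by the Corollary in §3.3. So $\mathcal C\otimes^{\mathbf L}\mathcal O_v$ has cohomology $H^1(T'_v)/\mathcal O_vc_v$ in degree $1$, $H^2(T'_v)$ in degree $2$, and none elsewhere.

It follows that the minimal free complex representing $\mathcal C_{\mathfrak q}$ lies in degrees $1$ and $2$. Its cohomology is torsion, so its differential is an injective square matrix. By Theorem 2 its determinant is a unit, since $\alpha\bar\alpha-\Psi(\alpha)^{-1}\notin\mathfrak q$. Hence $\mathcal C_{\mathfrak q}$ is acyclic, which proves finiteness.

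Because $\mathcal C$ is acyclic at $\mathfrak q$, its divisor pulls back to the divisor of $\mathcal C\otimes^{\mathbf L}\mathcal O_v$ [KM, Thm. 3]. Theorem 2 thus gives
$$\mathrm{length}\,\big(H^1(T'_v)/\mathcal O_vc_v\big)-\mathrm{length}\,H^2(T'_v)=\mathrm{ord}_v\,\rho .$$
Combining the places $v\mid p$ proves the lemma. ∎

## 5.2 Conclusion of the proof

The Poitou–Tate sequence for the Bloch–Kato local conditions is
$$H^1(T')\to\mathcal H\to\mathrm{Sel}^\vee\to H^2(T')\to\bigoplus_{v\mid N}H^0(K_v,W)^\vee\to H^0(K,W)^\vee\to0,$$
where $\vee$ denotes the Pontryagin dual.

The submodule $\mathcal O_pc$ has finite index in $H^1(T')$, and it injects into the torsion-free module $\mathcal H$. So the kernel of the first map is $H^1(T')_{\rm tors}=H^0(K,W')$. Dividing by $\mathcal O_pc$ gives the exact sequence
$$0\to H^0(K,W')\to\frac{H^1(T')}{\mathcal O_pc}\to\frac{\mathcal H}{\mathcal O_pc}\to\mathrm{Sel}^\vee\to H^2(T')\to\bigoplus_{v\mid N}H^0(K_v,W)^\vee\to H^0(K,W)^\vee\to0 .$$
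Every term other than $\mathrm{Sel}^\vee$ is known to be finite, so $\mathrm{Sel}$ is finite too. Take the alternating product of the orders, and insert Lemma 6 and the Corollary. The result is
$$\frac{\|\rho\mathcal L\|}{\mathrm{vol}(X)}\cdot\#H^0(K,W)\cdot\#H^0(K,W')=\|\rho\|\cdot\#\mathrm{Sel}\cdot\prod_{v\mid N}\#H^0(K_v,W).$$
Cancelling $\|\rho\|$ and using (3.1), we obtain (2.1). Since $p$ was arbitrary, Proposition 1 proves the Main Theorem. ∎
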